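# On graphs that are $s$-geodesic transitive for large $s$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weiss proved that no finite graph of valency at least three is 8-arc transitive. There is no such bound for geodesics, since several classical families are geodesic transitive and have unbounded diameter. We prove that these families are the only obstruction. There is an absolute constant $s_0$ such that every finite connected $s_0$-geodesic transitive graph is geodesic transitive and lies in an explicit list. The list consists of the cycles, the Hamming, Johnson, Grassmann, dual polar and forms graphs, and their halved, folded and doubled relatives.

**Keywords:** Graphs; geodesic-transitivity; distance-transitivity; arc-transitivity

## 1 Introduction

The study of highly arc transitive graphs began with Tutte's theorem that a finite cubic graph is at most 5-arc transitive. Weiss [30] showed that no finite graph of valency at least three is 8-arc transitive.

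Devillers, Jin, Li and Praeger [10] considered the corresponding condition on shortest paths. A connected graph $\Gamma$ of diameter at least $s$ is *$(G,s)$-geodesic transitive* if $G\le \operatorname{Aut}\Gamma$ is transitive on the geodesics of length $i$ for each $i\le s$. It is *geodesic transitive* if this holds with $s$ equal to the diameter. They showed that the Johnson, Hamming and Odd graphs are geodesic transitive, so $s$ is unbounded. They compared $s$-distance, $s$-geodesic and $s$-arc transitivity for $s=2$, and asked what happens for larger $s$.

Later work has treated small $s$ under conditions on the girth or the valency. For example, Jin and Praeger [15] and Huang [13, 14] obtained reduction theorems for $3\le s\le 8$ and girth $2s-2$ or $2s-1$. Hua [12] examined the known distance transitive graphs, and showed that all graphs in Table 1 are geodesic transitive. For their definitions see [6, Chapter 9].

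**Table 1.** Geodesic transitive graphs of unbounded diameter

| Family | Graphs |
|---|---|
| Cycles | $C_n$ |
| Hamming | Hamming graphs, folded cubes, halved cubes, folded halved cubes |
| Johnson | Johnson, folded Johnson, Odd and doubled Odd graphs |
| Grassmann | Grassmann and doubled Grassmann graphs |
| Polar | dual polar and half dual polar graphs |
| Forms | bilinear, alternating and Hermitian forms graphs |

Our main result is that transitivity on geodesics of bounded length already forces a graph to be in this table.

**Theorem 1.1** *There is an absolute constant $s_0$ such that every finite connected $s_0$-geodesic transitive graph is one of the graphs in Table 1.*

Nothing is assumed about the valency, the girth or primitivity. Nor is the graph assumed to be distance regular. We obtain the analogue of Weiss's theorem for geodesics.

**Corollary 1.2** *If a finite connected graph is $s$-geodesic transitive but not geodesic transitive, then $s<s_0$.*

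Theorem 1.1 is proved in Section 7. The main step is to show that each geodesic of a suitable length $t$ lies in a convex geodesic transitive subgraph of diameter $t$. These subgraphs play the part of the quads and hexes of a near polygon [7].

Counting arguments (Section 4) show that a vertex stabiliser induces a very large, almost 2-transitive group. Such groups are classified in Section 3. A large composition factor then yields a subgroup whose fixed vertices contain the required subgraph (Sections 5 and 6). Finally we identify the subgraphs and recover $\Gamma$ from them.

**Remark 1.3** The proof depends on the classification of finite simple groups. It proceeds by contradiction along a sequence of graphs, and gives no numerical value for $s_0$. The Foster graph is geodesic transitive of diameter 8, so Theorem 1.1 requires $s_0\ge 9$.

## 2 Preliminaries

Graphs are finite, simple and connected unless stated otherwise. Let $\Gamma$ be $(G,s)$-geodesic transitive of valency $k$. For $d(w,x)=i<s$ put
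$$B(w,x)=\Gamma(x)\cap\Gamma_{i+1}(w),\quad C(w,x)=\Gamma(x)\cap\Gamma_{i-1}(w),\quad N(w,x)=\Gamma(x)\setminus B(w,x).$$
The stabiliser of a geodesic from $w$ to $x$ is transitive on $B(w,x)$. If $v$ lies on such a geodesic, then $C(v,x)\subseteq C(w,x)$ and $N(v,x)\subseteq N(w,x)$. Write
$$b_i=|B(w,x)|,\qquad c_i=|C(w,x)|,\qquad \delta_i=1-b_i/k,\qquad a=k-b_1,\qquad \kappa=k/a.$$

Let $\Delta$ be the graph induced on $\Gamma(x)$. The closed neighbourhood $y^\perp$ of $y$ in $\Delta$ has size $a$. Vertices $y,z$ of $\Delta$ are *twins* if $y^\perp=z^\perp$. Two non-adjacent vertices of $\Delta$ have a constant number $\mu$ of common neighbours in $\Delta$, and $b_1\mu\le a^2$. Each 2-geodesic of $\Gamma$ lies in exactly $\nu=c_2-1-\mu$ induced quadrangles.

**Sequences.** Throughout, $(\Gamma,G)$ runs through a sequence with $k\ge3$ and $s\to\infty$. To prove Theorem 1.1 it suffices to show that some term is in Table 1. We pass to subsequences, including diagonal ones, without comment. Distances such as $i,j,t$ are fixed, and implied constants may depend on them. We write $f\lesssim g$ for $f=O(g)$.

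The first lemma uses the averaging argument of Babai and Szegedy [2].

**Lemma 2.1** *We have $b_i\ge k/(2i+1)$. In particular $\mu\le 3k/\kappa^2$.*

**Proof.** A geodesic of length $2i+1$ that starts in a ball of radius $i$ must leave it. Each arc of a random geodesic is uniformly distributed. Hence $|\Gamma_i(w)|\le(2i+1)|\Gamma_i(w)|\,b_i/k$. $\Box$

So a random walk of fixed length is a geodesic with probability bounded away from zero. The same holds for the union of two independent random geodesics from a vertex. This has two consequences, which we call *averaging*:

- an event of probability $1-o(1)$ occurs for some geodesic;
- a non-negative $G$-invariant function of the walk is, on geodesics, at most a constant times its mean.

**Lemma 2.2** *Suppose that a graph has independence number $\alpha$, and that non-adjacent vertices have at most $c$ common neighbours. Then $\alpha$ cliques cover all but at most $\alpha^2c$ of its vertices.*

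**Proof.** Let $I$ be a largest coclique. At most $\alpha^2c$ vertices have two neighbours in $I$. Each $y\in I$ forms a clique with the vertices whose only neighbour in $I$ is $y$. $\Box$

**Flats.** Fix $t$. Suppose that sets $D(y,z)$ with $C(y,z)\subseteq D(y,z)\subseteq\Gamma(z)$ are assigned $G$-equivariantly to the pairs with $1\le d(y,z)\le t$. A set of vertices is *closed* if it contains $D(y,z)$ whenever it contains such a pair. A *flat* is the smallest closed set containing a given pair at distance $t$.

**Lemma 2.3** *Suppose that, for $d(w,x)=t$,*

*(F1) some closed set contains $w$ and $x$ but not all of $B(w,x)$;*

*(F2) $D(w,x)$ meets $B(v,x)$ whenever $d(v,x)<t$.*

*Then each flat is a convex geodesic transitive subgraph of diameter $t$.*

**Proof.** A flat $\Sigma$ is connected. All flats have the same size, so $\Sigma$ is the flat of each of its pairs $y,z$ at distance $t$. Hence $\Sigma$ is $G_{y,z}$-invariant, and by (F1) it misses $B(y,z)$. So no two vertices of $\Sigma$ are at distance greater than $t$, and $\Sigma$ is convex. Also $G_\Sigma$ is transitive on the $t$-geodesics of $\Sigma$.

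Call $x\in\Sigma$ good if $d(w,x)=t$ for some $w\in\Sigma$. By (F2), a shorter geodesic of $\Sigma$ ending at a good vertex can be extended in $\Sigma$. A neighbour $x'\in\Sigma$ of $x$ has $d(x',w)\ge t-1$, and $w$ is good, so $x'$ is good. Thus all vertices are good, and every geodesic of $\Sigma$ extends to a $t$-geodesic of $\Sigma$. $\Box$

**Atoms.** We use an idea of Wielandt. Let $S=M/M_0$ be a non-abelian composition factor of a finite group. The subnormal subgroups covering $S$ are closed under intersection. Indeed, if $Z_1\trianglelefteq M$ and $Z_2$ is subnormal in $M$, and both cover $S$, then a long commutator $[Z_1,Z_2,\dots,Z_2]$ lies in both and covers $S$. The general case follows by descending a subnormal series.

The smallest subnormal subgroup $A$ covering $S$ is the *atom* of $S$. It has a unique maximal normal subgroup, with quotient $S$. So $S$ is a composition factor of every non-trivial image of $A$. Hence

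$$A\text{ fixes pointwise each }A\text{-invariant set smaller than the minimal degree of }S.\tag{1}$$

## 3 Permutation groups with a large orbit on pairs

In this section $X$ is transitive on a set $\Omega$ of size $m\to\infty$, and one orbit of $X$ contains all but a proportion $\varepsilon\le 1/2$ of $\Omega^2$.

**Lemma 3.1** *(i) An intransitive subgroup of $X$ has index at least $1/(3\varepsilon)$.*

*(ii) Let a subset of $\Omega$ have density $\delta$, where $\varepsilon=o(\delta^2)$. With probability $1-o(1)$, two independent random images of it meet in $(1+o(1))\delta^2m$ points.*

**Proof.** (i) The index exceeds the dimension $e$ of some non-trivial irreducible submodule of $\mathbb C^\Omega$. Scale the matrix of the orthogonal projection onto it to have diagonal entries 1. Its entries have mean 0 and mean square modulus $1/e$. They are constant on the large orbit, so have modulus at most $2\varepsilon$ there. Thus $1/e\le\varepsilon+4\varepsilon^2$.

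(ii) A pair in the large orbit lies in a random image with probability at most $\delta^2/(1-\varepsilon)$. So the density of the intersection has mean $\delta^2$ and second moment at most $\delta^4/(1-\varepsilon)^2+\varepsilon\delta^2$. Apply Chebyshev's inequality. $\Box$

Call a subset *intermediate* if its density lies between $m^{-o(1)}$ and $1-m^{-o(1)}$.

**Proposition 3.2** *Suppose that $X$ is primitive, $\varepsilon\le m^{-1/2+o(1)}$ and $\log|X|/\log m\to\infty$. Then one of the following holds, with $n\to\infty$.*

*(a) $X$ is 2-transitive with normal subgroup $A_n$, $PSL(n,q)$ or $ASL(n,q)$, acting on points.*

*(b) $X$ is 2-transitive with normal subgroup $q^n{:}Sp(n,q)$ or $Sp(n,2)$.*

*(c) $X\le X_1\wr S_2$ in product action, where $X_1$ is as in (a) or (b), and $X$ contains the direct square of the normal subgroup named there.*

*(d) $X$ has a normal subgroup which is $A_n$ on pairs, $PSL(n,q)$ on lines, or $q^{2n}{:}SL(n,q)$ on the lines of $PG(n+1,q)$ skew to a fixed subspace of codimension 2.*

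**Proof.** No $X$-invariant subset of $\Omega^2$ is intermediate. If $X$ is 2-transitive, the list of such groups [11, §7.7] gives (a) or (b). In general we use the O'Nan–Scott theorem.

*Almost simple type.* By [18], since $|X|>m^9$, either $X$ is alternating or symmetric on subsets or partitions, or it is classical in a subspace action. Here $n\to\infty$. In the first case the stabiliser of a point (for subsets) or of a pair (for partitions) is intransitive. Lemma 3.1(i) then leaves only subsets of size at most 2.

In the classical case let the natural module be $\mathbb F_q^n$. The stabiliser of a suitable 1-space is intransitive, so $m\le q^{(2+o(1))n}$. Up to duality, the subspaces therefore have bounded dimension, and dimension at most 2 in the linear case. Each of the following conditions defines an intermediate invariant set of pairs:

- perpendicularity, for a group preserving a form;
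- $U_1\le U_2'$, for a linear group acting on pairs $\{U_1,U_2\}$ of subspaces;
- $Q(v)=0$, for $Sp(n,q)$ with $q>2$ acting on quadratic forms $Q$ and $Q+(v,\cdot)^2$.

This leaves (a), (b) and (d).

*Simple diagonal type.* Let the socle be $T^h$. The order condition gives $\log h/\log|T|\to\infty$. The greatest multiplicity of an entry of an $h$-tuple is constant on each suborbit. It takes any given value with probability $O(|T|^{3/2}h^{-1/2})=o(1)$, a contradiction.

*Affine type with primitive linear stabiliser $H\le GL(V)$.* The structure theorem of Liebeck and Shalev [21] describes primitive linear groups of large base size. Up to field automorphisms, $H$ lies in a tensor product of a group of bounded base size with symmetric groups and classical groups over subfields. These act on natural modules of distinct dimensions, and $H$ contains their perfect residuals.

All factors except the one of largest dimension have total order $m^{O(1)}$. So $H$ has a normal alternating or quasisimple classical subgroup with natural module $W=\mathbb F_q^n$, where $V=W\otimes\mathbb F_q^j$ and $j=o(n)$. For a hyperplane $W_0$ of $W$, the subgroup $(W_0\otimes\mathbb F_q^j){:}H_{W_0}$ is intransitive. In the alternating case $W_0$ can be chosen so that its index is at most $n^{O(1)}q^j$, contrary to Lemma 3.1(i). In the classical case the index is at most $q^{n+j}$, so $j\le2$.

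If a form on $W$ is preserved, the elements of $V$ with totally singular support form an intermediate set, unless $j=1$ and the group is symplectic. This leaves (a), (b) and (d).

*The remaining types.* Here $X\le X_1\wr S_h$ in product action on $\Omega_1^h$, with $h\ge2$ and $X_1$ primitive. The number of agreeing coordinates is an invariant of pairs. So $\varepsilon\ge 1/|\Omega_1|$, and $h=2$.

The orbitals of $X_1$ other than the largest have total valency $m^{o(1)}$. Their union is therefore closed under composition, so is an equivalence relation. Hence $X_1$ is 2-transitive, and is as in (a) or (b). By Goursat's lemma, either (c) holds, or $X$ is affine with a diagonal $SL$ or $Sp$ acting on $W\oplus W$ or $W\oplus W^*$. The zeros of an invariant pairing would form an intermediate set. This leaves $SL$ on $W\oplus W$, which is in (d). $\Box$

We call $X$ *symplectic* in case (b), and in case (c) with $X_1$ as in (b). Otherwise $\Omega$ consists of the points, or the lines, of a set or a projective or affine space, or of the pairs of points from two such spaces. The *rank* of a subspace is the least number of points spanning it. In case (c), "subspace" means a pair of subspaces, and ranks are added. A composition factor is *large* if it is alternating or classical of degree or dimension tending to infinity.

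**Lemma 3.3** *Let $X$ be as in Proposition 3.2, and let $Y\le X$ have index $m^{O(1)}$.*

*(i) In cases (a) and (b), $Y$ has exactly one large composition factor. It has order at least $|X|m^{-O(1)}$ and minimal degree $m^{1-o(1)}$.*

*(ii) Suppose that $Y\le X_\omega$ has an orbit $B$ of density at least $1-m^{-1/5}$. If $X$ is symplectic, then $B$ is an $X_\omega$-orbit and $Y$ has the same large composition factors as $X_\omega$. Otherwise there is a subspace $U$ of bounded rank such that $B$ is the set of elements disjoint from $U$, and $Y$ induces at least the alternating or special linear group on each quotient by $U$.*

*In the last situation, in cases (c) and (d), the elements inside $U$ lie in orbits of size $m^{o(1)}$, and all other orbits have size at least $m^{1/2-o(1)}$.*

**Proof.** Let $W$ be the natural set or module, taking each factor in turn in case (c). For a set, [11, Theorem 5.2A] gives an invariant subset $U$ of bounded size such that $Y$ induces at least $\mathrm{Alt}(W\setminus U)$.

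In a classical group, a maximal subgroup of index $q^{O(n)}$ not containing the simple group is reducible, or is an orthogonal group inside a symplectic group [17, 19]. Passing to it divides the index of $Y$ by at least $q^{n/3}$. Repeat with its largest classical factor. After boundedly many steps we have invariant subspaces $U\le W'\le W$, with $\dim U$ and $\operatorname{codim}W'$ bounded, such that $Y$ induces a classical group over $\mathbb F_q$ on $W'/U$. This group is linear if the original one is. This proves (i).

In (ii), no $Y$-invariant subset of $\Omega$ is intermediate. An invariant proper subspace of bounded codimension would give one, so $W'=W$. In the symplectic case we apply the argument to the classical group in $X_\omega$. Then $U=0$, by considering $U^\perp$, and no additional quadratic form is preserved. So $Y$ contains that classical group.

Otherwise, each orbit on the elements disjoint from $U$ has density $m^{-o(1)}$, so $B$ is the only one. In case (c) we use here that $Y$ meets each direct factor in a subgroup of index $m^{O(1)}$. The orbit sizes follow from the action on the quotient by $U$. $\Box$

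## 4 Intersection numbers

In this section we obtain the estimates needed to apply Proposition 3.2.

A *line system* is a $G$-invariant set of maximal cliques, called *lines*, such that each edge lies on exactly one line and the number $r$ of lines on a vertex satisfies $r\lesssim\kappa^{1+o(1)}$. We may assume that either our sequence has a line system or no subsequence has one.

Given a line system, let $\ell$ be the size of a line $Q$. Then $G_Q$ is 2-transitive on $Q$. Two lines on $x$ contain a non-adjacent pair, so $G_x$ is 2-transitive on the lines on $x$.

For $d(w,x)=i$, let $\mathcal N(w,x)$ be the set of lines on $x$ that miss $B(w,x)$, and put $n_i=|\mathcal N(w,x)|$. Every other line on $x$ has the same number $\psi_i$ of points at distance $i$ from $w$. The middle edge of a $(2i+1)$-geodesic shows that $\psi_i\le\ell/2$.

**Lemma 4.1** *If $b_1\mu\le a^2/200$, then there is a line system.*

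**Proof.** The function $\rho(y,z)=|y^\perp\setminus z^\perp|$ is a pseudometric on $\Delta$, and $\sum_{z\in y^\perp}\rho(y,z)=b_1\mu$. So at least $9a/10$ vertices $z\in y^\perp$ have $\rho(y,z)\le a/20$. If $\rho(y,y')\le a/5$, then these sets for $y$ and $y'$ meet, and so $\rho(y,y')\le a/10$.

Thus $\rho\le a/10$ is an equivalence relation. Its classes are cliques, since $\mu\le a/100$. They have size at least $9a/10$, so they are maximal cliques. For a triangle $xyz$, the value of $\rho(y,z)$ depends only on the number of common neighbours of $x,y,z$, so it is symmetric in the three vertices. Hence the classes, each with $x$ adjoined, form a line system. $\Box$

**Lemma 4.2** *Suppose that some $c_j>1$, and that $c_2=1$ or $\kappa\to\infty$. Then, for some $j$, the sets $C(w,x)$ with $d(w,x)=j$ are not cliques.*

**Proof.** Suppose that they are all cliques. If $c_2=1$, take $j$ least with $c_j>1$. There are internally disjoint geodesics $w,y,\dots,y',x$ and $w,z,\dots,z',x$, with $y\sim z$ and $y'\sim z'$. If $d(y,z')=j-2$, then $y',z'\in C(y,x)$. Otherwise there are two $(j-1)$-geodesics from $y$ to $z'$. Both contradict $c_{j-1}=1$.

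Now let $c_2>1$, and let $w,y,y',x$ be a geodesic. There are no induced quadrangles. So the vertices of the clique $P=C(x,w)$ have nested neighbourhoods in the clique $P'=C(w,x)$. These neighbourhoods all have size $c_2$. Hence $P$ and $P'$ are completely joined, $|P'|=c_2$, and $P=\Gamma(w)\cap\Gamma(y')$.

Take $z\in P\setminus\{y\}$. As $w$ is adjacent to $y,z$ but not to $y'$, there is a vertex $u\ne z$ adjacent to $y,y'$ but not to $z$. For each $x\in B(w,y')$ we have $u\not\sim x$, since otherwise $u\in P'$. So the clique $\Gamma(u)\cap\Gamma(x)$, which contains $y'$, misses $B(w,y')$ and equals $P'$. Thus $P'=\Gamma(u)\cap\Gamma(z)$ is independent of $x$. This gives $b_2\le a$, contrary to Lemma 2.1. $\Box$

**Lemma 4.3** *(i) If there is a line system, then some $n_i>1$. (ii) We have $k\to\infty$. (iii) If there is no line system, then $\kappa\to\infty$.*

**Proof.** (i) Otherwise each $C(w,x)$ lies on one line through $x$. Then $c_2=1$, and all $c_j=1$ by Lemma 4.2. So every path of fixed length whose consecutive edges lie on different lines is a geodesic. The incidence graph of points and lines is then locally 20-arc transitive. If $r,\ell\ge3$, this contradicts the bound 9 of van Bon and Stellmacher [5]. Otherwise we suppress the vertices of valency 2 and contradict Weiss's theorem.

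(ii) We use compactness, as in [8]. If $k$ is bounded, the graphs converge locally to an infinite locally finite distance transitive graph. By Macpherson's theorem [22] this is a tree of cliques, contrary to (i).

(iii) Suppose first that $\nu\ge1$; we derive Terwilliger's inequality. For an edge $xy$, the edges between $B(y,x)$ and $B(x,y)$ form a $\nu$-regular bipartite graph, which has a perfect matching. Let $d(w,y)=d(w,x)+1=i$. Comparing the sums of $d(w,\cdot)$ over $\Gamma(y)$ and $\Gamma(x)$ gives
$$b_i-c_i\le b_{i-1}-c_{i-1}-a-1.$$
Hence $\kappa\to\infty$.

Now suppose that $\nu=0$ and $\kappa$ is bounded. Then $\mu\gtrsim k$ by Lemma 4.1. By [6, Theorem 1.16.3], $\Delta$ is the $e$-clique extension of a strongly regular graph without induced quadrangles, on $v$ vertices, where $e\le v$. In that graph the common neighbours of two non-adjacent vertices form a clique of size $\mu/e\gtrsim v$. By the Delsarte bound its least eigenvalue is bounded. By Neumaier's bound [23], $\mu/e$ is then bounded. So $k$ is bounded, contrary to (ii). $\Box$

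**Lemma 4.4** *If $\kappa\to\infty$, then $c_j\le\kappa^{o(1)}(1+k/\kappa^2)$ for every $j$.*

**Proof.** Let $\alpha$ be the independence number of $C(w',x)$ for $d(w',x)=j$. Fix $w\in\Gamma_i(x)$ with $i\ge1$. Choose $w'\in\Gamma_j(x)$ at random, and then a largest coclique $I$ of $C(w',x)$ at random.

The variable $Z=|I\cap N(w,x)|$ has mean $\alpha\delta_i$ and second moment at most $\alpha\delta_i+\alpha^2\delta_i^2/(1-\delta_1)$. Hence
$$\Pr(Z>0)\ge\Big(\frac1{\alpha\delta_i}+\frac1{1-\delta_1}\Big)^{-1}.$$
If $d(w,w')=i+j$, then $Z=0$. The probability of this event is bounded away from zero, so $\alpha\delta_i=O(1)$. It is also at least $1-j\delta_{i+j}$, so $\delta_{i+j}\gtrsim\alpha\delta_i$. Iterating from $\delta_1=1/\kappa$ gives $\alpha^T\lesssim\kappa$ for each fixed $T$. So $\alpha\le\kappa^{o(1)}$. For $j=2$ the result follows from $c_2\le\alpha(\mu+1)$.

Let $d(w,x)=j\ge3$. Call $y\in C(x,w)$ and $y'\in C(w,x)$ *related* if $d(y,y')=j-2$. Each vertex is related to $c_{j-1}$ others. By Lemma 2.2 there are cliques, one in each set, containing at least $(c_j/\alpha^2-2c_2)c_{j-1}$ related pairs. Fix one such pair $(y,y')$. All but $c_{j-1}^2$ of these pairs $(z,z')$ satisfy
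$$z\sim y,\qquad d(z,y')=j-1,\qquad z'\in C(z,y').$$
At most $kc_{j-1}$ pairs in $\Gamma$ satisfy these conditions. For random neighbours $w$ of $y$ and $x$ of $y'$, the probability that $w\sim z$ and $x\sim z'$ is at most $\kappa^{-2}$. Averaging gives $c_j\lesssim\alpha^2(c_{j-1}+k/\kappa^2)$, and the result follows by induction. $\Box$

In the next lemma, $F(w,x)$ is either the subset $N(w,x)$ of $\Omega=\Gamma(x)$, or the subset $\mathcal N(w,x)$ of the set $\Omega$ of lines on $x$. Let $f_i$ be its size when $d(w,x)=i$.

**Lemma 4.5** *Suppose that $f_i=o(|\Omega|)$ for all $i$, and that the conclusion of Lemma 4.2 holds. Then $f_{i-1}<f_i$ for infinitely many $i$.*

**Proof.** We have $f_0<f_1$. Suppose that $f_{i-1}<f_i$, and let $d(z,x)=i-1$. With $j$ as in Lemma 4.2, choose $u\in\Gamma_j(z)$ at random, and then a random non-adjacent pair $y,y'\in C(u,z)$. This pair is uniform among the non-adjacent pairs of $\Gamma(z)$.

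Since $G_{z,x}$ is transitive on $\Omega\setminus F(z,x)$, each element of this set lies in $F(y',x)$ for only a proportion $o(1)$ of the $y'\in B(x,z)$. By averaging, there is a choice with $d(u,x)=i-1+j$ and $F(y,x)\ne F(y',x)$. Both sets lie in $F(u,x)$, so $f_{i-1+j}>f_i$. $\Box$

Such growth forces a large group. Let $X_i$ be the group induced on $\Omega$ by the stabiliser of the first $i$ edges of a long geodesic from $x$. If $f_{i-1}<f_i$, then $X_i$ preserves a non-empty set of at most $f_i$ points in an $X_{i-1}$-orbit of size $|\Omega|-f_{i-1}$. Hence
$$|X_{i-1}:X_i|\ge(|\Omega|-f_{i-1})/f_i.\tag{2}$$

## 5 Graphs with a line system

Throughout this section there is a line system, and $X$ is the group induced by $G_x$ on the $r$ lines on $x$. We determine $X$ and then construct flats.

### 5.1 The group on lines

**Lemma 5.1** *If $\ell>r$, then no line is contained in a set $\Gamma_i(w)$.*

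**Proof.** There are more vertices than lines, so some function on the vertices has sum zero on each line and is non-zero at $w$. Average it over $G_w$, and let $u_i$ be its value on $\Gamma_i(w)$. Then $\psi_iu_i+(\ell-\psi_i)u_{i+1}=0$, so every $u_i$ is non-zero. $\Box$

The proof of the next lemma is in the style of Ivanov's diameter bound [6, §5.9].

**Lemma 5.2** *Suppose that $\ell>r$, or that all $c_j=1$. If $i\ge2$ and $n_{i-1}<n_i$, then $n_i<n_{2i}$.*

**Proof.** Suppose that $n_i=n_{2i}$. Take a geodesic $u,\dots,z,\dots,v$ with $d(u,z)=i+1$ and $d(z,v)=i-1$. Choose $Q\in\mathcal N(u,v)\setminus\mathcal N(z,v)$, and $y\in Q$ with $d(z,y)=i$.

We show that each $Q'\in\mathcal N(u,z)$ has more than $\psi_i$ points within distance $i$ of $y$, so that $Q'\in\mathcal N(y,z)$. One such point is $z$. If $Q'$ meets $C(u,z)$, it does so in $\psi_i$ points $p$. Each has $\mathcal N(p,v)=\mathcal N(u,v)\ni Q$, so $d(p,y)\le i$.

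Otherwise, by Lemma 5.1, all $c_j=1$ and $\psi_i=1$. Take $p\in Q'\setminus\{z\}$, so $d(u,p)=i+1$ and $d(p,v)=i$. Suppose that $Q\notin\mathcal N(p,v)$. Then some line lies in $\mathcal N(p,v)\setminus\mathcal N(u,v)$. It has a point $y'$ with $d(u,y')=2i+1$, and both $p$ and $z$ lie on geodesics from $u$ to $y'$. This contradicts $c_{2i+1}=1$. So again $d(p,y)\le i$.

The set $\mathcal N(y,z)$ also contains the first line of the geodesic from $z$ to $v$, which is not in $\mathcal N(u,z)$. Thus $n_i>n_{i+1}$, which is impossible. $\Box$

**Lemma 5.3** *We have $r\to\infty$ and $n_i\le r^{1/2+o(1)}$, and $n_{i-1}<n_i$ for infinitely many $i$. The group $X$ is as in Proposition 3.2(a) or (b).*

**Proof.** Let $x$ be the midpoint of a $2i$-geodesic from $w$ to $w'$. A line in $\mathcal N(w,x)\cap\mathcal N(w',x)$ is contained in $\Gamma_i(w)\cap\Gamma_i(w')$.

If $\ell>r$ there is no such line, and $r\to\infty$ by Lemmas 4.3(i) and 5.2. If $\ell\le r$, then $k\le r^2$, so $r\to\infty$, $\kappa\to\infty$ and $k\le\kappa^{2+o(1)}$. By Lemma 4.4 there are then at most $c_{2i}^{\,i}\le r^{o(1)}$ such lines. In both cases Lemma 3.1(ii) and averaging give the bound on $n_i$.

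The growth of $n_i$ follows from Lemmas 4.3(i) and 5.2, or from Lemmas 4.2 and 4.5. By (2), $\log|X|/\log r\to\infty$. $\Box$

### 5.2 Pointwise stabilisers of lines

Call $Y\le G_x$ *ample at $x$* if its image in $X$ has index $r^{O(1)}$. That image then has a unique large composition factor. Let $A_x(Y)\trianglelefteq Y$ be its atom. A subnormal subgroup of $Y$ is ample at $x$ if and only if it contains $A_x(Y)$, and in that case it has the same atom. We write $G_{(Q)}$ for the pointwise stabiliser of $Q$.

**Lemma 5.4** *If $x\in Q$, then $G_{(Q)}$ is ample at $x$.*

**Proof.** Suppose not, and let $S$ be the large composition factor of $X_Q$. Then $S$ is a composition factor of the point stabiliser in the 2-transitive group $G_Q^Q$. So $G_Q^Q$ is also as in Proposition 3.2(a) or (b), and $\ell\le r^{1+o(1)}$. In these groups a two-point stabiliser has no composition factor isomorphic to $S$.

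For $y\in Q\setminus\{x\}$, the group $G_{x,y}$ has index at most $r\ell$ in $G_x$, and is transitive on the lines on $x$ other than $Q$. By Lemma 3.3(ii), its image in $X$ has $S$ as a composition factor. So its normal subgroup $G_{(Q)}$ covers this factor, a contradiction. $\Box$

**Lemma 5.5** *If $\ell\ge3$, then $A_x(G_{(Q)})$ is the same for all $x\in Q$.*

**Proof.** Otherwise these atoms are pairwise distinct, as $G_Q$ is 2-transitive. Put $A=A_x(G_{(Q)})$. Consider geodesics $x=x_0,x_1,\dots$ with $x_1\in Q$, and let $Q_i$ be the line $x_ix_{i+1}$. We show by induction that $A$ is subnormal in $G_{(Q_i)}$. Assume this for $i$, and put $y=x_{i+1}$.

Suppose that $A$ moves a line on $y$. Then it covers the large factor at $y$, and so $A=A_y(G_{(Q_i)})$. For $i=0$ this contradicts distinctness. For $i\ge1$, the stabiliser of $x_0,\dots,x_i,Q_i$ normalises $A$ and moves $y$ to $\ell-\psi_i\ge2$ points of $Q_i$. This again contradicts distinctness. So $A$ is subnormal in the kernel $T$ of $G_y$ on the lines on $y$.

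Suppose that $A$ moves a point of $Q_{i+1}$. A point stabiliser in a 2-transitive group has at most one large composition factor. So $T$ induces exactly one on each line $Q'$ on $y$. If $A(Q')$ is its atom in $T$, then $A=A(Q_{i+1})$. The stabiliser of $x_0,\dots,x_{i+1}$ normalises $A$ and moves $Q_{i+1}$, so two of the atoms $A(Q')$ coincide. By 2-transitivity they all do. Then $A=A(Q_i)$ acts non-trivially on $Q_i$, which is false. This completes the induction.

Choose $j$ with $n_j>1$. As $A$ fixes $x_j$, by (1) it fixes each line of $\mathcal N(x_j,x)$, and so a line on $x$ other than $Q$. Since $A\trianglelefteq G_{x,Q}$, it fixes all lines on $x$, a contradiction. $\Box$

**Lemma 5.6** *Let $\ell\ge3$, and let $H$ be the pointwise stabiliser of lines $Q_1,\dots,Q_j$, where consecutive lines meet. Then $H$ is ample at each point $y$ of these lines, and $A_y(H)$ is independent of $y$.*

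**Proof.** First note that the conclusion passes from $H$ to any subgroup of index at most $r$. For let $A$ be the common atom and $M$ its maximal normal subgroup. By Lemma 3.3(i), a subgroup $Y\le A$ is ample at $y$ if and only if $|A:YM|\le r^{O(1)}$. This condition does not involve $y$.

The case $j=1$ is given by Lemmas 5.4 and 5.5. For $j>1$, let $H'$ be the stabiliser of $Q_j$ in the pointwise stabiliser of $Q_1,\dots,Q_{j-1}$. Let $H''$ be the stabiliser of $Q_1$ in the pointwise stabiliser of $Q_2,\dots,Q_j$. By induction and the first paragraph, each has a common atom on its $j-1$ lines.

These two groups normalise each other, and both are ample at a point of $Q_1\cap Q_2$. So they have the same atom, and it lies in $H=H'\cap H''$. Since $H$ is normal in both, the result follows. $\Box$

### 5.3 Flats

**Proposition 5.7** *The group $X$ is as in Proposition 3.2(a). Let $D(y,z)$ be the set of neighbours of $z$ on the lines of $\mathcal N(y,z)$. Then (F1) and (F2) hold whenever $n_{t-1}<n_t$. For large $t$, a vertex and any 100 of its neighbours lie in a common flat.*

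**Proof.** The stabiliser of a geodesic from $x$ is ample at $x$. This follows from Lemma 5.6 if $\ell\ge3$, and from its index if $\ell=2$. By Lemmas 3.3(ii) and 5.3, $X$ is not symplectic, and the sets $\mathcal N(w,x)$ are subspaces whose ranks tend to infinity with $d(w,x)$. As $X$ is transitive on the subspaces of each rank, the last assertion follows. Condition (F2) holds because $n_t>n_i$ for $i<t$.

Let $d(w,x)=t$, $K=G_{w,x}$ and $A=A_x(K)$. Since $A\trianglelefteq K$, the lines on $x$ fixed by $A$ are exactly those of $\mathcal N(w,x)$.

Suppose that $A$ stabilises a line $Q$ at bounded distance from $x$. The normal subgroup $K\cap G_{(Q)}$ of $K_Q$ is ample at $x$, by Lemma 5.6 or because $\ell=2$. So it contains $A$, and $A$ fixes $Q$ pointwise.

Choose $T$ with $n_T>n_t$, and let $\Phi$ be the set of fixed vertices of $A$ within distance $T$ of $x$. No $y\in\Phi$ has $d(y,x)=T$, since by (1) $A$ would fix the $n_T$ lines of $\mathcal N(y,x)$. If $y,z\in\Phi$ and $d(y,z)\le t$, then $A$ fixes each line of $\mathcal N(y,z)$, and fixes it pointwise. So $\Phi$ is closed. It misses $B(w,x)$, which proves (F1). $\Box$

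## 6 Graphs without a line system

Throughout this section no subsequence has a line system. By Lemmas 2.1, 4.1, 4.3 and 4.4,
$$\kappa\to\infty,\qquad 1\le\mu,\qquad a/\kappa\lesssim\mu\lesssim a/\kappa,\qquad c_j\le\kappa^{o(1)}\mu.\tag{3}$$

Call a clique *big* if it has at least $a\kappa^{-o(1)}$ vertices. Two maximal cliques meet in at most $c_2\le a\kappa^{-1+o(1)}$ vertices. So, by inclusion and exclusion, an edge lies in at most $\kappa^{o(1)}$ members of any $G$-orbit of big maximal cliques.

**Lemma 6.1** *We have $c_j\le\kappa^{o(1)}$ for all $j$, and $k=\kappa^{2+o(1)}$.*

**Proof.** By (3) it suffices to show that $\mu\le\kappa^{o(1)}$. Let $w,y,y',x$ be a geodesic, and put $P=C(x,w)$ and $P'=C(w,x)$. The edges between $P$ and $P'$ form a $c_2$-regular bipartite graph of density $\eta=c_2/c_3\ge\kappa^{-o(1)}$.

*Step 1: $\nu\le\kappa^{o(1)}$.* Each of the $c_2$ neighbours $u$ of $y'$ in $P$ has $\nu$ neighbours $v\in P'$ at distance 2 from $y'$. By the Cauchy–Schwarz inequality there are at least $\eta c_2\nu^2$ walks $u,v,u'$ with $u,u'\in P\cap\Gamma(y')$ and $v$ of this kind. By transitivity, at least $\eta\nu^2$ of them have $u=y$. Of these, $\nu$ have $u'=y$.

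Given $y,y',x$, there are at most $\nu^2$ possible pairs $(v,u')$, since $yy'xv$ and $u'y'xv$ are induced quadrangles. A random neighbour $w$ of $y$ is adjacent to a given $u'\ne y$ with probability at most $\max(a,c_2)/k\le\kappa^{-1+o(1)}$. By averaging, $\eta\nu^2\le\nu+\nu^2\kappa^{-1+o(1)}$, as required.

From now on suppose that $\mu\ge\kappa^\epsilon$ for some fixed $\epsilon>0$.

*Step 2: there is a big clique.* The bipartite graph has at least $c_2^4$ closed 4-walks starting in $P$. So there are at least $\eta c_2^2$ edges $zz'$ with $z\in P\cap\Gamma(y')$ and $z'\in P'\cap\Gamma(y)$. All but $2(\nu+1)c_2$ of them lie inside $\Gamma(y)\cap\Gamma(y')$. For a given edge $zz'$ there, the probability that $w\sim z$ and $x\sim z'$ is at most $\kappa^{-2}$. By averaging, $\Gamma(y)\cap\Gamma(y')$ contains $\gtrsim\eta c_2^2\kappa^2\gtrsim\eta a^2$ edges.

It therefore has a subgraph of minimum valency $\gtrsim\eta a$. Non-adjacent vertices have at most $\mu\lesssim a/\kappa$ common neighbours in it, so its independence number is $O(1/\eta)$. Lemma 2.2 now gives a big clique.

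*Step 3.* Take a $G$-orbit of big maximal cliques, with $h\le\kappa^{o(1)}$ members on each edge. It has $\kappa^{1+o(1)}$ members on $x$. As it is not a line system, $h\ge2$.

Form the symmetric matrix indexed by the members on $x$, with zero diagonal and other entries $|Q\cap Q'|-1$. Its entries sum to at least $k$, so its fourth power has trace at least $a^4\kappa^{-o(1)}$. This trace counts cyclic sequences $Q_1,\dots,Q_4$ together with vertices $y_i\in Q_i\cap Q_{i+1}$ of $\Delta$.

At most $kah^4c_2^2\le a^4\kappa^{-1+o(1)}$ of these have $y_3\in y_1^\perp$, and likewise for $y_2,y_4$. Each quadruple $(y_i)$ is counted at most $h^4$ times. Hence $\Delta$ has at least $a^4\kappa^{-o(1)}$ induced quadrangles. But it has at most $k^2\mu\nu\lesssim a^4\nu/\mu$ of them. This contradicts Step 1. $\Box$

Let $\Omega$ be a system of maximal blocks for $G_x$ on $\Gamma(x)$, chosen so that twins lie in the same block. Let $X$ be the primitive group induced on $\Omega$, and put $m=|\Omega|$.

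**Lemma 6.2** *The blocks have size $\kappa^{o(1)}$, and $X$ is not 2-transitive.*

**Proof.** The blocks are cliques, since $G_{x,y}$ is transitive on the $b_1>k/2$ vertices of $\Delta$ outside $y^\perp$. Also, a vertex $z$ of $\Delta$ in a $G_{x,y}$-orbit of size $\kappa^{o(1)}$ is a twin of $y$. For otherwise the images of $z^\perp$ would cover those $b_1$ vertices.

Suppose that $X$ is 2-transitive. Since $\mu\ge1$, any two blocks are joined by an edge and by a non-edge. A vertex $y$ has the same number $e$ of neighbours in each block not contained in $y^\perp$. If $e=0$, two blocks would be joined completely or not at all. So $e\ge1$ and $m\le a$. Hence the blocks are big.

Suppose that the blocks are not maximal cliques of $\Delta$. Then $y\in P$ is joined to all of some other block $P'$. By 2-transitivity, some $z\in P'$ is joined to all of $P$. Given $y$, there are at most $a/|P|$ choices for $P'$, and then at most $\mu$ for $z$. So $z$ is a twin of $y$, a contradiction.

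Thus $Q=P\cup\{x\}$ is a big maximal clique of $\Gamma$, and $G_{x,Q}$ is transitive on $P$. If $G_Q$ is transitive on $Q$, then the images of $Q$ form a line system with $r=m$. Otherwise $G_Q$ fixes $x$, and each edge lies in $|P|+1>\kappa$ images of $Q$. Both are impossible.

So $X$ is not 2-transitive. The pairs of blocks joined by a non-edge form one orbital, and all other pairs are completely joined. By primitivity, two blocks joined by a non-edge are both completely joined to a third. So the blocks have size at most $\mu$. $\Box$

**Proposition 6.3** *The group $X$ is as in Proposition 3.2(c) or (d), and is not symplectic. There are sets $D(y,z)$ satisfying (F1) and (F2) for every $t$. For large $t$, a vertex and any 100 of its neighbours lie in a common flat.*

**Proof.** If $x$ is the midpoint of a $2i$-geodesic from $w$ to $w'$, then $|N(w,x)\cap N(w',x)|\le c_{2i}^{\,i}\le\kappa^{o(1)}$. So Lemma 3.1(ii) and averaging give $\delta_i\lesssim\kappa^{-1/2}=m^{-1/4+o(1)}$.

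It follows that $N(w,x)$ is a union of blocks, since otherwise it would meet every block that meets $B(w,x)$. By Lemmas 4.2 and 4.5, and (2) applied to the blocks, $\log|X|/\log m\to\infty$. Thus Proposition 3.2 applies, with $\varepsilon\le1/\kappa$.

The stabiliser of an $i$-geodesic from $x$ has index at most $k^i$ in $G_x$. By Lemma 3.3(ii) and the growth of $\delta_i$, the group $X$ is not symplectic, and $B(w,x)$ is the union of the blocks disjoint from a subspace $U(w,x)$. Let $D(w,x)$ be the union of the blocks inside $U(w,x)$. It has size $m^{o(1)}$, and it contains the small invariant set $C(w,x)$. The case $i=1$ shows that $\Delta$ contains induced quadrangles, so $\nu\ge1$.

We claim that $U(w,x)$ has rank $2i$ when $d(w,x)=i$, with rank $i$ in each factor in case (c). A subspace of rank $\rho$ has $m^{\rho/2+o(1)}$ images, so $\rho\le2i$.

For the lower bound, fix a geodesic $x_1,\dots,x_i$ and choose $x_0\in B(x_i,x_1)$ at random. Put $u_1=x_0$. Choose $u_{h+1}$ at random so that $u_hx_hx_{h+1}u_{h+1}$ is an induced quadrangle. Then $u_h\in C(x_0,x_h)$ for each $h$. Each step follows a random edge of a $\nu$-regular bipartite graph, so $u_i$ takes no value with probability greater than $1/b_{i-1}$. Hence $u_i\in B(x_1,x_i)$ with probability $1-o(1)$. Thus $U(x_0,x_i)$ contains both $U(x_1,x_i)$ and an element of $\Omega$ disjoint from it. The claim follows by induction.

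By the claim, if $d(v,x)<d(w,x)$ then $U(w,x)$ contains an element of $\Omega$ disjoint from $U(v,x)$. In the last case of (d), we use that two subspaces of codimension 2 have a common complement. This is (F2). The last assertion of the proposition also follows from the claim.

Finally, $G_{w,x}$ induces on $B(w,x)$ a composition factor of minimal degree at least $m^{1/2-o(1)}$. By (1), the fixed vertices of its atom form a closed set. This proves (F1). $\Box$

## 7 Proof of Theorem 1.1

By Lemma 2.3 and Propositions 5.7 and 6.3, our graphs contain geodesic transitive flats of arbitrarily large diameter. We first identify the flats, and then $\Gamma$.

### 7.1 The flats

We use the following results on distance transitive graphs of valency at least 3 and sufficiently large diameter $d$.

- **(R1)** Halving and folding, each at most once, gives a primitive graph [6, §4.2]. If that graph is in Table 1, then so is the original graph [1].
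- **(R2)** A primitive graph is a Hamming graph, or has an affine or almost simple automorphism group [24].
- **(R3)** A primitive graph is in Table 1 if its group is affine [3], or has alternating socle [20], or has linear socle [4].
- **(R4)** The diameter is at most $5\log_2 v$, where $v$ is the number of vertices [25].

**Proposition 7.1** *Every geodesic transitive graph of sufficiently large diameter is in Table 1.*

**Proof.** Halving and folding preserve geodesic transitivity, because geodesics lift. So, by (R1)–(R3), it suffices to consider a sequence of primitive graphs with $d\to\infty$ and $G$ almost simple, where the socle is neither alternating nor linear.

Propositions 5.7 and 6.3 apply to this sequence. So $H=G_x$ maps onto a group $X$ as in Proposition 3.2 that is not symplectic. In particular $H$ has a large alternating or linear composition factor. Hence $G$ is unitary, symplectic or orthogonal of dimension $n\to\infty$.

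We have $|G:H|\le(d+1)|H|$, so $|H|^3\ge|G|$ by (R4). By [19], $H$ is a geometric subgroup. From the lists in [17], a geometric subgroup of this order with such a composition factor either has type $GL_{n/2}.2$, or stabilises a totally singular $j$-space with $j\to\infty$. In the first case $H$ has only one large composition factor, and induces on it an automorphism outside $P\Gamma L$. This does not happen in $X$.

In the second case, describe a pair $U,U'$ of $j$-spaces by $e=j-\dim(U\cap U')$ and the rank $f$ of the form on $U\times U'$. In a distance transitive graph $k\le|\Gamma_i(x)|$ for $1\le i<d$, so adjacency is one of the two smallest non-trivial orbitals.

If $j$ is less than the Witt index, the standard subdegree formulae show that these are $(e,f)=(1,0)$ and $(1,1)$. For either choice, the pairs at distance 2 include both pairs of the other type and pairs with $e=2$. This is impossible. So $j$ is the Witt index, and the graph is a dual polar or half dual polar graph, or the distance-2 graph of one. The latter is not distance transitive, since distances 3 and 4 both become 2. $\Box$

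### 7.2 Covering graphs

Fix $t\ge1000$ so large that the flats are in Table 1, and that a vertex and any 100 of its neighbours lie in a flat. In this subsection we assume that $c_2>1$.

The local graph of a flat then has one of three forms. Here a *projective space* may be a set, whose lines are its pairs.

| Type | Flat, possibly folded | Local graph |
|---|---|---|
| I | Hamming, dual polar, Hermitian forms | disjoint cliques indexed by the points of a projective space |
| II | Johnson, Grassmann, bilinear forms | clique extension of a grid whose rows and columns are the points of two projective spaces |
| III | halved cube, half dual polar, alternating forms | clique extension of the line graph of a projective space |

The lines of these spaces are determined by distances. In type I they are the sets $\mathcal N(w,x)$ with $d(w,x)=2$. In type II they are the sets of rows, or of columns, that meet such a set $C(w,x)$. In type III they are the twin classes.

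These descriptions, including the Veblen–Young axioms, can be checked on at most 100 neighbours of $x$ at a time. As flats are convex, they hold for $\Delta$ itself. Let $\mathcal P_x$ be the resulting space, or pair of spaces.

For a subspace $U$ of $\mathcal P_x$, let $\Gamma(x,U)$ be the convex closure of $x$ and the neighbours of $x$ lying in $U$. If $U$ has rank at most 50, then $\Gamma(x,U)$ lies in a flat and is the standard subgraph on $U$ there.

**Lemma 7.2** *There is a covering $p:\Theta\to\Gamma$, where $\Theta$ is an unfolded graph of the same family as the flats, such that $p$ preserves distances up to 10. The lifts of elements of $G$ form a group $\tilde G$ that is transitive on the 10-geodesics of $\Theta$.*

**Proof.** Suppose first that the flats are not forms graphs. Define a chamber to be a vertex $x$ together with a maximal flag of $\mathcal P_x$. In type II we include an ordering of the two spaces. Chambers at $x$ have their usual adjacencies.

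The flag determines a twin class of $\Delta$, which together with $x$ forms a clique $E$. For $y\in E$, the points and lines of the residues of $E$ in $\mathcal P_x$ and $\mathcal P_y$ correspond, through the maximal cliques and the subgraphs $\Gamma(x,U)$ that contain $E$. This identifies the two residues. Call corresponding chambers 0-adjacent, and take a connected component of the resulting chamber system.

Its residues involving 0 and subspaces of small rank are the same as in a flat. All other adjacencies commute with 0-adjacency. So it has type $C_n$, $A_n$ or $D_n$ in types I, II and III respectively, and its residues of type $C_3$ are buildings. By Tits's local theorem [28, Corollary 3], its universal 2-cover is therefore a building, possibly not thick.

By the classification of spherical buildings [27], the graph $\Theta$ on the residues of cotype 0 belongs to the stated family. Residues that are buildings lift isomorphically. This applies to the residues of the vertices and of the subgraphs $\Gamma(x,U)$. So $\Theta$ covers $\Gamma$, and distances up to 10 are preserved. The group $G$ lifts because the cover is universal.

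Now suppose that the flats are forms graphs. The automorphisms of forms graphs are affine [6, §9.5]. So the subgraphs $\Gamma(x,U)$ carry compatible affine structures. Each edge $xy$ therefore gives a bijection $\Gamma(x)\to\Gamma(y)$, $u\mapsto u+y-x$, which we call *transport*.

Let $\Theta$ be the forms graph of the same family with local geometry isomorphic to $\mathcal P_x$. A *frame* at $x$ is a bijection $\Theta(0)\to\Gamma(x)$ that extends to an isomorphism of the standard subgraphs on each subspace of rank at most 20.

Frames exist. To see this, fix an isomorphism on a subspace $U_0$ of rank 4 (in each space), and extend the collineation it induces to all of $\mathcal P_x$. Each $U\supseteq U_0$ of rank at most 50 carries a unique isomorphism that extends the given one and induces this collineation. Uniqueness holds because an automorphism inducing the trivial collineation is a scalar. So these isomorphisms are compatible.

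Each $u\in\Theta(0)$ permutes the set of all frames, by transport along the edge labelled $u$. These permutations commute, and satisfy every additive relation supported on a subspace of rank at most 6. Indeed, the effect of such a relation on any one further label can be computed in a flat. These relations define the additive group of $\Theta$, since they include bilinearity and the three-variable identity for a quadratic map.

So this group acts on frames, and an orbit gives the covering $p$. Two frames at one vertex differ by a permutation of $\Theta(0)$ that preserves the relations, and hence by an automorphism of $\Theta$. Therefore $G$ lifts. $\Box$

**Lemma 7.3** *If $c_2>1$, then $\Gamma$ is in Table 1.*

**Proof.** The fibres of $p$ are blocks for $\tilde G$, and distinct vertices of a fibre are at distance greater than 10. We use three known facts, each for large degree or rank.

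- A group transitive on the $j$-subsets of an $n$-set, where $6\le j\le n/2$, contains $A_n$ [11].
- A collineation group transitive on the $j$-subspaces of $\mathbb F_q^n$, where $2\le j\le n-2$, contains $PSL(n,q)$ [9, 16].
- A chamber transitive group of a finite thick irreducible building contains the simple group of Lie type [26].

Suppose that $\Theta$ is a forms graph. Then $\tilde G_0$ is transitive on the lines of $\mathcal P_x$, or on the pairs of lines in type II. So it contains the special linear group of an underlying space. Each non-zero vertex is moved a distance 1 or 2 by some transvection. Hence the fibre of 0 is trivial.

Suppose that $\Theta=H(n,\ell)$ with $\ell\ge3$. Suppose that the fibre of 0 is non-trivial, with least non-zero weight $e$. By Lemma 5.6, the pointwise stabiliser of the first two lines on 0 induces at least $A_{n-2}$ on the other coordinates. Also $\tilde G_0$ is transitive on the words of weight 2. So each pair of non-zero first entries occurs in a word of the fibre with support $\{1,\dots,e\}$. Two of these words agree in the first entry, and so are at distance less than $e$. This contradicts vertex transitivity.

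In the remaining cases $\tilde G$ is distance transitive. For Johnson and Grassmann graphs this follows from the first two facts, applied to the action on vertices. For the other graphs, those facts show that a vertex stabiliser induces at least $A_n$ or $PSL(n,q)$ on $\mathcal P_x$. This suffices for cubes and halved cubes. For dual polar and half dual polar graphs we then apply the third fact to the associated thick building.

A non-trivial block of a distance transitive group is a bipartite half or an antipodal class [6, §4.2]. So $\Gamma$ is $\Theta$ or its folded graph. $\Box$

### 7.3 Completion of the proof

**Proof of Theorem 1.1.** Suppose that the theorem is false, and take a sequence of counterexamples with $s\to\infty$. By Lemma 7.3 we may assume that $c_2=1$. Then $\mu=0$, so there is a line system.

By Proposition 7.1, the flats of large diameter are Odd, doubled Odd or doubled Grassmann graphs. The flat of $w$ and $x$ contains all of $N(w,x)$. So the lines are edges, and $\Gamma$ has no odd cycle of bounded length.

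Let $\Gamma^*$ be $\Gamma$ if $\Gamma$ is bipartite, and its bipartite double otherwise. Let $\Gamma'$ be a halved graph of $\Gamma^*$. Then $\Gamma'$ is $s'$-geodesic transitive with $s'\to\infty$. As in the flats, the common neighbours of two vertices at distance 2 in $\Gamma'$ form a $(q+1)\times(q+1)$ grid, where $q\ge1$. By Lemma 7.3, $\Gamma'$ is a Johnson, folded Johnson or Grassmann graph.

The neighbourhoods of the vertices in the other half of $\Gamma^*$ are cliques of $\Gamma'$ that partition its edges. They are maximal, since $c_3<k$. They have size $k$, and $k$ of them pass through each vertex. Hence $\Gamma'$ is the Johnson or Grassmann graph on the $j$-subsets or $j$-subspaces of a set or space of size or dimension $2j+1$. So $\Gamma^*$ is a doubled Odd or doubled Grassmann graph.

If $\Gamma\ne\Gamma^*$, then $\Gamma$ is the quotient of $\Gamma^*$ by an involution that interchanges the halves and centralises $G$. By the facts quoted in Lemma 7.3, $G$ contains $A_{2j+1}$ or $PSL(2j+1,q)$. The only such involution is the antipodal map of a doubled Odd graph, and then $\Gamma$ is an Odd graph.

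In every case $\Gamma$ is in Table 1, a contradiction. $\Box$

Corollary 1.2 follows, since the graphs of Table 1 are geodesic transitive [10, 12].
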